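\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\IO}{\mathtt{Influence\_Order}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\cp}{cp}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{A Superlogarithmic Lower Bound for\\ Distributed Hypergraph Maximal Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study \emph{hypergraph maximal matching (HMM)}, the task of choosing a maximal independent set of hyperedges, in the LOCAL model. On $n$-node hypergraphs of unrestricted rank, network decomposition solves it in $O(\log^2 n)$ randomized rounds and in $\tilde O(\log^2 n)$ deterministic rounds. The best previous lower bound is $\Omega(\log n/\log\log n)$, by Balliu et al.\ [JACM 2021, SODA 2023] for deterministic algorithms and by Khoury and Schild [2026] for randomized ones. We prove two results.
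\begin{itemize}
\item HMM requires $\Omega((\log n/\log\log n)^{3/2})$ rounds, even with shared randomness and success probability $2^{-n^{1/6}}$. Thus, a classical greedy symmetry-breaking problem has no $\tilde O(\log n)$-round algorithm.
\item HMM is complete for greedy problems with only \emph{constant} overhead in time. If it can be solved in $T(n)$ rounds, then every sequential local (SLOCAL) algorithm of locality $r$ can be simulated in $O(r\cdot T(\mathrm{poly}(n)))$ rounds. This holds both for deterministic and for randomized algorithms.
\end{itemize}
The hard instances have exponentially many hyperedges; by Luby's algorithm, superpolynomially many are necessary. Both results come from a procedure that extracts an ordering of an arbitrary network from any HMM algorithm, by comparing how strongly the inputs influence adjacent outputs.
\end{abstract}

\section{Introduction}

Many distributed algorithms for independent sets are parallel schedules of sequential ones. For \emph{maximum weight independent set (MWIS)}, Bar-Yehuda et al.\ \cite{BCGS17} schedule the local-ratio method through repeated calls to a \emph{maximal independent set (MIS)} algorithm. Gil \cite{Gil24} schedules a primal-dual procedure along an ordered coloring and pays a constant number of rounds per color. Faster approximation algorithms avoid long schedules by sparsification \cite{KKSS20} or by local rounding \cite{FGGKR23,FK25}.

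For MIS itself, $O(\log n)$ randomized rounds suffice \cite{Lub86,ABI86}, as do $\tilde O(\log^{5/3}n)$ deterministic rounds \cite{GG24}. The randomized lower bound of $\Omega(\sqrt{\log n/\log\log n})$ \cite{KMW16} was raised by Khoury and Schild, first to $\Omega(\sqrt{\log n})$ \cite{KS25} and recently to $\Omega(\log n/\log\log n)$ \cite{KS26}. The last bound was known earlier for deterministic algorithms \cite{BBHORS21}.

Often, the objects competing for a place in the independent set are local structures rather than single nodes, and two structures conflict when they share a node. This is \emph{hypergraph maximal matching (HMM)}, a standard subroutine for edge coloring, matching approximation and low out-degree orientation \cite{FGK17,Har20}. With $m$ hyperedges, Luby's algorithm solves HMM in $O(\log m)$ rounds (see \cite{KNPR14}). The number of structures may be far larger than the number $n$ of nodes. Regardless of $m$, network decomposition solves HMM in $O(\log^2 n)$ randomized rounds \cite{LS93} and $\tilde O(\log^2 n)$ deterministic rounds \cite{GG24}.

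As for hardness, Balliu et al.\ \cite{BBKO23} prove a deterministic lower bound of $\Omega(\min\{\Delta k,\log_{\Delta k}n\})$ for degree $\Delta$ and rank $k$, which gives $\Omega(\log n/\log\log n)$. The same bound for randomized algorithms follows from \cite{KS26}, because an MIS of a graph is a maximal matching of its dual hypergraph.

\subsection{Our Objective and Motivation}

We ask whether $\tilde O(\log n)$ rounds always suffice for choosing a maximal independent set of local structures in an $n$-node network.

The natural setting for this question is the SLOCAL model of Ghaffari, Kuhn and Maus \cite{GKM17}, which captures greedy algorithms that process the nodes one at a time. They observe that such an algorithm can be run in $O(T)$ rounds, given an ordering of the nodes in which the endpoints of every increasing path are at distance at most $T$. The least such $T$ is the \emph{diameter} of the ordering. Schedules by colors, such as the one in \cite{Gil24}, and schedules by network decomposition are both of this form. Every graph has an ordering of diameter $O(\log^2 n)$ \cite{GKM17}.

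There are two obstacles to a superlogarithmic lower bound for HMM. First, an algorithm need not follow any ordering, and the constraints of HMM only forbid pairs of choices. Second, the lower bounds above rely on a skeleton that looks like a branching tree up to the running time. Such a skeleton has depth $O(\log n)$.

\subsection{Our Contributions}

We show that every HMM algorithm does contain an ordering, and that this is true on every skeleton. The ordering is recovered by a procedure called $\IO$.

\subparagraph*{Outline of Procedure $\IO$.}
Each node of a graph $G$ draws a random input, which determines a list of hyperedges. The lists are designed so that a maximal matching takes one hyperedge from each of them. The nodes simulate the given algorithm, and each node measures how likely its output is to survive the resampling of any single input. It turns out that for every edge, one endpoint is nearly as sensitive as the other to \emph{all} inputs simultaneously. Direct the edge towards that endpoint. A node is very sensitive to its own input, and this sensitivity persists along directed paths. Hence, a directed path cannot lead farther than the algorithm can see.

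\begin{lemma}\label{lem:main-intro}
Let $N$ be sufficiently large and let $n\ge N^{10}$. Let $\A$ be a $T$-round algorithm that solves HMM with probability at least $1-\delta$ on every hypergraph with node set $[n]$ and rank at most $N^{10}$. On every graph with identifiers in $[N]$, $\IO(\A)$ takes $2T+1$ rounds and returns an ordering of diameter at most $T$ with probability greater than $1-\delta-2^{-N^2}$. If $\A$ is deterministic, then the procedure can be made deterministic.
\end{lemma}

\subparagraph*{Our bounds.}
Table \ref{table:bounds} compares our lower bound with the known bounds. The first consequence of Lemma \ref{lem:main-intro}, proved in Section \ref{sec:complete}, is a completeness theorem.

\begin{table}
\centering
\begin{tabular}{|l|l|l|}
\hline
\textbf{Rounds} & \textbf{Algorithms} & \textbf{Notes}\\
\hline
$O(\log m)$ & randomized & \cite{Lub86,ABI86}\\
\hline
$O(\log^2 n)$ & randomized & by \cite{LS93}\\
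\hline
$\tilde O(\log^2 n)$ & deterministic & by \cite{GG24}\\
\hline
$\Omega(\log n/\log\log n)$ & deterministic & \cite{BBHORS21,BBKO23}; $m=\mathrm{poly}(n)$\\
\hline
$\Omega(\log n/\log\log n)$ & randomized & by \cite{KS26}; $m=\mathrm{poly}(n)$\\
\hline
$\Omega((\log n/\log\log n)^{3/2})$ & randomized & Theorem \ref{thm:lower-intro}; $m$ unrestricted\\
\hline
\end{tabular}
\caption{The LOCAL complexity of HMM with $n$ nodes and $m$ hyperedges.}
\label{table:bounds}
\end{table}

\begin{theorem}\label{thm:complete-intro}
Suppose that HMM can be solved in $T(n)\ge1$ rounds, deterministically (resp., with high probability). Then every SLOCAL algorithm of locality $r$ can be simulated in $O(r\cdot T(\mathrm{poly}(n)))$ rounds, deterministically (resp., with high probability).
\end{theorem}

Since HMM itself has locality $2$, its complexity equals the optimal overhead of simulating greedy algorithms, up to a constant factor and a polynomial change in $n$. The completeness results of \cite{GKM17} allow polylogarithmic overhead, so they do not distinguish between $\log n$ and $\log^2 n$.

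In Section \ref{sec:lower}, we apply Lemma \ref{lem:main-intro} to a grid in a Euclidean space of dimension $\Theta(\log n/\log\log n)$ and obtain our main result.

\begin{theorem}\label{thm:lower-intro}
Every LOCAL algorithm that solves HMM on $n$-node hypergraphs with probability at least $2^{-n^{1/6}}$ takes $\Omega((\log n/\log\log n)^{3/2})$ rounds. This holds even with shared randomness and identifiers $1,\dots,n$.
\end{theorem}

In contrast, a matching whose expected weight is within a factor $1-\epsilon$ of the maximum can be found in $O(\log n/\epsilon)$ rounds, by solving the problem inside each cluster of a low-diameter decomposition \cite{MPX13}. Hence, in hypergraphs, a maximal matching is polynomially harder to find than a nearly optimal one. For ordinary graphs, we get a bound in terms of the size of the solution.

\begin{corollary}\label{cor:mis}
Computing an MIS with constant probability on graphs with independence number at most $N$ takes $\Omega((\log N/\log\log N)^{3/2})$ rounds.
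\end{corollary}

Our instances have $2^{n^{\Theta(1)}}$ hyperedges. We therefore do not improve the lower bounds for MIS or maximal matching in graphs as a function of the number of nodes. We also leave open where the exponent of HMM lies between $3/2$ and $2$.

\subparagraph*{Relation to earlier techniques.}
The closest work is that of Khoury and Schild \cite{KS26}. From it comes the idea of replacing each skeleton node by a large clique and each skeleton edge by a random conflict graph. They exploit the absence of large conflict-free bicliques in a round elimination argument on a tree. We use a stronger sparsity property, familiar from two-source extractors \cite{CG88}, and compare influences in a single step. The comparison is a counting argument in the spirit of conditional Kolmogorov complexity \cite{Muc02}. In Section \ref{sec:lower}, representing nested sets by canonical centers is borrowed from convex body chasing \cite{BKLLS20}, and the final volume comparison is in the style of Besicovitch's inequality \cite{Bes52}.

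\section{Preliminaries}

For a graph $G=(V,E)$, we write $\Gamma(v)$ for the set of neighbors of $v$, and $B(v,T)$ for the set of nodes within distance $T$ of $v$. The graph $G^r$ joins nodes whose distance in $G$ is at most $r$.

\subparagraph*{The LOCAL model.}
Nodes have distinct identifiers from a known range of polynomial size and exchange messages of arbitrary length in synchronous rounds \cite{Lin92}. Local computation is unrestricted. After $T$ rounds, the output of a node is a function of the initial knowledge and the random tapes of the nodes within distance $T$.

\subparagraph*{Hypergraph maximal matching.}
A \emph{matching} is a set of pairwise disjoint hyperedges. It is \emph{maximal} if no hyperedge can be added to it. The \emph{rank} of a hypergraph is the largest size of a hyperedge. As in \cite{GKM17}, two nodes communicate if they share a hyperedge. Each node initially knows $n$ and the hyperedges containing it. It must output the matching hyperedge that contains it, if there is one.

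\subparagraph*{The SLOCAL model.}
An SLOCAL algorithm of \emph{locality} $r$ processes the nodes in an arbitrary given order \cite{GKM17}. When $v$ is processed, it reads the current states of all nodes within distance $r$, and then sets its own state and output.

\subparagraph*{Orderings.}
An \emph{ordering} of $G$ assigns distinct keys from a totally ordered set to the nodes. It has \emph{diameter} at most $T$ if $y\in B(v,T)$ whenever there is a path from $y$ to $v$ along which the keys increase.

\subparagraph*{Analytic tools.}
We write $|\cdot|$ for the Euclidean norm. The singular values of a $d\times d$ matrix $A$ are $\sigma_1(A)\ge\dots\ge\sigma_d(A)$. Their product is $|\det A|$ and their sum is the \emph{nuclear norm} $\|A\|_*$. By Weyl's inequality, $\sigma_k(A+A')\le\sigma_{k-\ell}(A')$ if $A$ has rank at most $\ell<k$. We use Brouwer's fixed point theorem, and two facts about a Lipschitz map $F$ from a ball $D\subset\mathbb R^d$ to $\mathbb R^d$ \cite[Chapter 3]{EG15}: its Jacobian matrix $F'$ exists almost everywhere, and $\vol(F(D))\le\int_D|\det F'|$.

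\section{The \texorpdfstring{$\IO$}{Influence Order} Procedure}\label{sec:procedure}

This section proves Lemma \ref{lem:main-intro}. We first construct the hypergraphs on which $\A$ is simulated. We then describe the procedure and analyze it. Throughout, $N$ is sufficiently large and
\begin{gather*}
\gamma=2^{2N^2},\qquad \theta=\gamma^{-N},\qquad M=\gamma^{2N+1},\qquad b=8\log_2M=O(N^3),\\
s=32N,\qquad q=s^2,\qquad t=bq,\qquad Q=2^{4Nb}.
\end{gather*}

\subsection{The Simulated Hypergraphs}

A \emph{label} is a triple $(v,a,j)\in[N]\times[M]\times[Q]$, and $v$ is its \emph{owner}. Let $L(v)$ be the set of labels owned by $v$, and let $L(v,a)\subseteq L(v)$ consist of those whose second entry is $a$. The total number of labels is $P=NMQ\le e^{3Nb}$.

Each label $x$ receives a word $\kappa_x\in[q]^t$. Labels $x,z$ are \emph{compatible}, written $x\sim z$, if their words differ in every position. For sets $U,W$ of labels, $\cp(U,W)$ denotes the number of compatible pairs in $U\times W$.

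\begin{lemma}\label{lem:words}
The words can be chosen so that the following hold.
\begin{enumerate}
\item[(P1)] For all $v,a$ and every set of at most $N$ labels not owned by $v$, some label in $L(v,a)$ is compatible with all of them.
\item[(P2)] If $u\ne v$, $U\subseteq L(u)$, $W\subseteq L(v)$ and $\min\{|U|,|W|\}\le M$, then $\cp(U,W)\le s(|U|+|W|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose the words independently and uniformly. A random word is compatible with $N$ fixed words with probability at least $(1-N/q)^t\ge e^{-2Nb}$. Thus, each of the $e^{O(N^2b)}$ requirements in (P1) fails with probability at most $\exp(-Qe^{-2Nb})\le\exp(-e^{Nb/2})$, and (P1) holds with probability $1-o(1)$.

Call two words \emph{far} if they agree in at most $t/s=bs$ positions. Two random words fail to be far with probability at most $\binom{t}{bs}q^{-bs}\le(e/s)^{bs}\le e^{-32Nb}$. Hence, all pairs are far with probability $1-o(1)$.

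Any $s$ pairwise far words occupy at least $st-\binom s2t/s\ge st/2$ of the cells in $[t]\times[q]$. A random word avoids all these cells with probability at most $e^{-st/(2q)}=e^{-sb/2}$. Now fix $U\subseteq L(u)$ and $W\subseteq L(v)$ with $u\neq v$ and $1\le|U|=|W|=\ell\le M$, and condition on pairwise far words for $U$. Since $M\le e^{b/8}$, the probability that every label in $W$ is compatible with at least $s$ labels in $U$ is at most
\[
\left(M^se^{-sb/2}\right)^\ell\le e^{-3sb\ell/8}=e^{-12Nb\ell}.
\]
There are at most $P^{2\ell}\le e^{6Nb\ell}$ such pairs $(U,W)$. Summing over $\ell$, we get the following with probability $1-o(1)$: for all $u\ne v$ and every nonempty $U\subseteq L(u)$ of size at most $M$, fewer than $|U|$ labels in $L(v)$ are compatible with $s$ or more labels in $U$.

This implies (P2) by induction on $|U|+|W|$. The claim is trivial if a set is empty. Otherwise, assume by symmetry that $|U|\le|W|$. Some label in $W$ is compatible with fewer than $s$ labels in $U$, and we delete it.
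\end{proof}

We fix the lexicographically first such choice of words, which every node can compute from $N$.

Let $G=(V,E)$ be a graph with $V\subseteq[N]$, and let $\omega\in[M]^V$ be a vector of \emph{inputs}. The hypergraph $H(G,\omega)$ has an \emph{agent} node for each $v\in[N]$. It has a \emph{resource} node $(\{u,v\},i,c)$ for each pair of distinct $u,v\in[N]$ and each $(i,c)\in[t]\times[q]$. These $O(N^9)$ nodes receive fixed identifiers in $[n]$, and the remaining nodes of $[n]$ are isolated. For every $v\in V$ and $x\in L(v,\omega_v)$, there is a hyperedge
\[
h(x)=\{v\}\cup\bigl\{(\{u,v\},i,\kappa_x(i))\mid u\in\Gamma(v),\ i\in[t]\bigr\},
\]
which is also said to be owned by $v$. The rank is less than $N^{10}$. Two hyperedges $h(x),h(z)$ intersect exactly when they have the same owner, or when their owners are adjacent and $x\not\sim z$.

\begin{observation}\label{obs:filled}
A maximal matching of $H(G,\omega)$ contains exactly one hyperedge owned by each $v\in V$, and the labels chosen for adjacent nodes are compatible.
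\end{observation}
\begin{proof}
Suppose that no hyperedge of $v$ is chosen. By (P1), some $x\in L(v,\omega_v)$ is compatible with the labels chosen for the neighbors of $v$, so $h(x)$ can be added. The other assertions hold in every matching.
\end{proof}

Fix the random tapes of $\A$. Let $X_v(\omega)$ be the first label in $L(v,\omega_v)$ whose hyperedge is output by agent $v$ when $\A$ runs on $H(G,\omega)$. If there is none, let $X_v(\omega)=(v,\omega_v,1)$. In the simulation, node $v$ of $G$ holds the tapes of agent $v$ and of the resources $(\{u,v\},i,c)$ with $u>v$.

\begin{observation}\label{obs:local}
$X_v(\omega)$ is determined by the inputs, neighbor sets and tapes of the nodes in $B(v,T)$.
\end{observation}
\begin{proof}
Agent $v$ lies only in hyperedges that it owns, and intersecting hyperedges have equal or adjacent owners. Consider a node of $H(G,\omega)$ within $T$ hops of agent $v$. By induction on the number of hops, all hyperedges containing it have owners in $B(v,T)$. If it is a resource $(\{y,y'\},i,c)$, then also $y,y'\in B(v,T)$.
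\end{proof}

\subsection{Comparing Influences}

For $v,y\in V$, let $\omega^{y\leftarrow a}$ be $\omega$ with its $y$-th entry replaced by $a$, and define
\[
\pi_v(y)=\frac1M\bigl|\{a\in[M]\mid X_v(\omega^{y\leftarrow a})=X_v(\omega)\}\bigr|.
\]
This quantity depends on $\omega$. It is small when the input of $y$ has a strong influence on the output of $v$. Since $X_v(\omega)\in L(v,\omega_v)$, and by Observation \ref{obs:local},
\begin{equation}\label{eq:ends}
\pi_v(v)=1/M<\theta,\qquad\text{and}\qquad \pi_v(y)=1\ \text{ for all } y\notin B(v,T).
\end{equation}
For adjacent nodes $u,v$, we draw an \emph{arc} $u\to v$ if
\begin{equation}\label{eq:arc}
\pi_u(y)\ge\pi_v(y)/\gamma\qquad\text{for every $y\in V$ with $\pi_v(y)\ge\theta$}.
\end{equation}
An edge may carry zero, one or two arcs.

\begin{algorithm}
\caption{Procedure $\IO(\A)$ at node $v$.}
\label{alg:io}
\begin{algorithmic}[1]
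\State draw $\omega_v\in[M]$ uniformly, and draw the tapes held by $v$
\State collect the inputs, neighbor sets and tapes of all nodes in $B(v,2T)$
\State compute $\pi_u$ for every $u\in B(v,T)$ \Comment{by simulating $\A$}
\State determine the arcs between nodes of $B(v,T)$ according to \eqref{eq:arc}
\State let $S_v$ be the set of nodes with a directed path to $v$ inside $B(v,T)$ \Comment{$v\in S_v$}
\State return the key $(|S_v|,v)$ \Comment{keys are compared lexicographically}
\end{algorithmic}
\end{algorithm}

\subparagraph*{Overview of Algorithm \ref{alg:io}.}
All communication takes place in line 2 and lasts $2T+1$ rounds. By Observation \ref{obs:local}, node $v$ can then evaluate $X_u$ for each $u\in B(v,T)$, both on the true inputs and after changing any one of them. This yields the arcs near $v$. The nodes are ordered by how many nodes can reach them.

We need two facts: directed paths do not lead far, and every edge carries an arc. The first always holds.

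\begin{observation}\label{obs:paths}
If there is a directed path from $y$ to $v$, then $y\in B(v,T)$.
\end{observation}
\begin{proof}
Take a simple path $y=v_\ell\to\dots\to v_1\to v_0=v$, so that $\ell<N$, and suppose that $y\notin B(v,T)$. Then $\pi_{v_0}(y)=1$. By \eqref{eq:arc} and induction, $\pi_{v_i}(y)\ge\gamma^{-i}\ge\theta$ for all $i\le\ell$. For $i=\ell$, this contradicts \eqref{eq:ends}.
\end{proof}

The second fact rests on the next lemma. It says that two compatible outputs can rarely be ranked in opposite ways by their sensitivity to two independent inputs.

\begin{lemma}\label{lem:pair}
Let $u\ne v$. Let $\alpha,\beta$ be independent random variables with finite ranges, and let $X\in L(u)$ and $Z\in L(v)$ be functions of $(\alpha,\beta)$. Write
\[
p(x)=\Pr[X=x],\qquad p_\alpha(x)=\Pr[X=x\mid\alpha],\qquad p_\beta(x)=\Pr[X=x\mid\beta],
\]
and define $g,g_\alpha,g_\beta$ in the same way for $Z$. Let $\mathcal B$ be the event that $X\sim Z$ and
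\[
g_\beta(Z)\ge\theta,\qquad p_\beta(X)<g_\beta(Z)/\gamma,\qquad p_\alpha(X)\ge\theta,\qquad g_\alpha(Z)<p_\alpha(X)/\gamma.
\]
Then $\Pr[\mathcal B]\le7s/\gamma$.
\end{lemma}
\begin{proof}
Every compatible pair $(x,z)\in L(u)\times L(v)$ belongs to at least one of the following sets:
\begin{align*}
K_0&=\{(x,z)\mid x\sim z,\ p(x)<1/M,\ g(z)<1/M\},\\
K_1&=\{(x,z)\mid x\sim z,\ p(x)\ge\max\{g(z),1/M\}\},\\
K_2&=\{(x,z)\mid x\sim z,\ g(z)\ge\max\{p(x),1/M\}\}.
\end{align*}

Consider $K_0$. If $\mathcal B$ occurs with $(X,Z)=(x,z)$, then $p_\alpha(x)\ge\theta$ and $g_\beta(z)\ge\theta$. For fixed $x,z$, these two events are independent. By Markov's inequality,
\[
\Pr[\mathcal B,\ (X,Z)\in K_0]\le\theta^{-2}\sum_{(x,z)\in K_0}p(x)g(z).
\]
To bound the sum, put each $x$ with $p(x)<1/M$ in a set $U$ with probability $Mp(x)$, and each $z$ with $g(z)<1/M$ in a set $W$ with probability $Mg(z)$, all independently. Both sets have expected size at most $M$. Split $U$ into at most $1+|U|/M$ parts of size at most $M$, and apply (P2) to each part. This gives
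\[
M^2\sum_{(x,z)\in K_0}p(x)g(z)=\mathbb E[\cp(U,W)]\le s\cdot\mathbb E\bigl[|U|+(1+|U|/M)|W|\bigr]\le3sM.
\]
Therefore, $\Pr[\mathcal B,\ (X,Z)\in K_0]\le3s/(M\theta^2)=3s/\gamma$.

Consider $K_1$, and condition on $\beta$. A pair $(x,z)$ occurs with conditional probability at most $p_\beta(x)$, and it can contribute to $\mathcal B$ only if $p_\beta(x)<g_\beta(z)/\gamma$. Averaging over $\beta$, we obtain
\[
\Pr[\mathcal B,\ (X,Z)\in K_1]\le\frac1\gamma\sum_{(x,z)\in K_1}g(z).
\]
For $\tau>0$, let $U_\tau=\{x\mid p(x)\ge\max\{\tau,1/M\}\}$ and $W_\tau=\{z\mid g(z)\ge\tau\}$. Then $|U_\tau|\le M$, and each $(x,z)\in K_1$ with $g(z)\ge\tau$ lies in $U_\tau\times W_\tau$. By (P2),
\[
\sum_{(x,z)\in K_1}g(z)\le\int_0^\infty\cp(U_\tau,W_\tau)\,d\tau\le s\int_0^\infty(|U_\tau|+|W_\tau|)\,d\tau\le2s.
\]
Thus, $K_1$ contributes at most $2s/\gamma$. So does $K_2$, by the symmetric argument that conditions on $\alpha$ and uses $g_\alpha(Z)<p_\alpha(X)/\gamma$.
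\end{proof}

\begin{corollary}\label{cor:arcs}
For fixed tapes and uniform $\omega$, the probability that some edge $\{u,v\}$ has $X_u(\omega)\sim X_v(\omega)$ but carries no arc is less than $2^{-N^2}$.
\end{corollary}
\begin{proof}
If $\{u,v\}$ carries no arc, then there are $y,y'\in V$ with
\[
\pi_v(y)\ge\theta,\qquad\pi_u(y)<\pi_v(y)/\gamma,\qquad\pi_u(y')\ge\theta,\qquad\pi_v(y')<\pi_u(y')/\gamma.
\]
The second and fourth inequalities force $y\ne y'$. Fix $u,v,y,y'$ and all inputs except $\alpha=\omega_y$ and $\beta=\omega_{y'}$. Set $X=X_u(\omega)$ and $Z=X_v(\omega)$. Resampling $\alpha$ keeps $\beta$ fixed, so $\pi_u(y)=p_\beta(X)$ and $\pi_v(y)=g_\beta(Z)$. Likewise, $\pi_u(y')=p_\alpha(X)$ and $\pi_v(y')=g_\alpha(Z)$. Hence, the four inequalities together with $X\sim Z$ form the event $\mathcal B$ of Lemma \ref{lem:pair}. A union bound gives $N^4\cdot7s/\gamma=224N^52^{-2N^2}<2^{-N^2}$.
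\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:main-intro}]
For every $\omega$, algorithm $\A$ succeeds on $H(G,\omega)$ with probability at least $1-\delta$. When it does, adjacent outputs are compatible by Observation \ref{obs:filled}. By Corollary \ref{cor:arcs}, every edge carries an arc with probability greater than $1-\delta-2^{-N^2}$. Assume that this happens.

By Observation \ref{obs:paths}, every directed path ending at $v$ lies inside $B(v,T)$. So $S_v$ is the set of \emph{all} nodes with a directed path to $v$, and $u\to v$ implies $S_u\subseteq S_v$. Thus, the sets of adjacent nodes are nested, and the node with the smaller key has the smaller set or the same set. If there is an increasing path from $y$ to $v$, then $y\in S_y\subseteq S_v\subseteq B(v,T)$, as required.

Finally, let $\A$ be deterministic. There are at most $2^{N^2}$ graphs whose node set is contained in $[N]$. For each of them, a uniform vector in $[M]^N$ fails with probability less than $2^{-N^2}$. Hence, some vector succeeds on all of them. Every node $v$ finds the lexicographically first such vector by exhaustive search and uses its $v$-th entry as $\omega_v$.
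\end{proof}

\begin{remark}\label{rem:general}
The bound on the diameter used only that $X_v(\omega)\in L(v,\omega_v)$, that $X_v$ depends on $\omega$ only through the inputs in $B(v,T)$, and that adjacent outputs are compatible with probability at least $1-\delta$. In particular, $\A$ may use shared randomness, which is fixed together with the tapes.
\end{remark}

\section{Completeness for Greedy Problems}\label{sec:complete}

The following is the precise form of Theorem \ref{thm:complete-intro}, which is obtained by taking $N=\mathrm{poly}(n)$.

\begin{theorem}\label{thm:complete}
HMM has an SLOCAL algorithm of locality $2$. Conversely, let $N$ be sufficiently large, and suppose that HMM on the node set $[N^{10}]$ can be solved in $T\ge1$ rounds with failure probability $\delta$. Then every SLOCAL algorithm of locality $r$ can be simulated on graphs with identifiers in $[N]$ in $O(rT)$ rounds, with failure probability at most $\delta+2^{-N^2}$. The simulation is deterministic if the HMM algorithm is.
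\end{theorem}
\begin{proof}
For the first assertion, process a node $v$ as follows. If an already recorded hyperedge contains $v$, then $v$ outputs it. Otherwise, if some hyperedge containing $v$ is disjoint from all recorded hyperedges, then $v$ records and outputs one such hyperedge. Otherwise, $v$ is unmatched, and no hyperedge containing it can be recorded later. Each recorded hyperedge that matters to $v$ is stored within distance $2$ of it, and the recorded hyperedges form a maximal matching.

For the converse, run $\IO$ on $G^r$, which takes $r(2T+1)$ rounds in $G$. Assume that the resulting ordering has diameter at most $T$ in $G^r$. Let $C_v$ be the set of nodes with an increasing path to $v$ in $G^r$. When a node of $C_v$ is processed, each node that it reads either belongs to $C_v$ or is still in its initial state. Therefore, $v$ can compute its output by processing only $C_v$, in increasing order of keys. All the information needed for this lies within distance $r(T+1)$ of $v$ in $G$.
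\end{proof}

\section{Lower Bound from Euclidean Grids}\label{sec:lower}

It remains to find a small graph all of whose orderings have large diameter. Let $d=2^\ell$ be sufficiently large. The graph $G_d=(V,E)$ has node set
\[
V=d^{-1/2}\,\mathbb Z^d\cap[-d^2,d^2]^d,
\]
and distinct nodes $u,v$ are adjacent if $|u-v|\le6$. We have $|V|\le(2d^{5/2}+1)^d\le d^{3d}$. Let $D$ be the closed Euclidean ball of radius $d^2$ around the origin. Rounding each coordinate towards zero shows that every point of $D$ is within distance $1$ of $V$.

\begin{lemma}\label{lem:grid}
Every ordering of $G_d$ has diameter greater than $d^{3/2}/120000$.
\end{lemma}

\subparagraph*{Overview of the proof.}
An ordering of small diameter assigns nested sets to nearby nodes. We interpolate the centers of these sets to a map $F:D\to\mathbb R^d$. This map moves every point only slightly compared with the radius of $D$, so its image is large. However, nesting places the centers near any point along a curve, which forces $F$ to shrink volume.

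\subsection{From an Ordering to a Map}

Fix an ordering of diameter at most $T$, where $T\geq 1$, and let $R=6T$. Let $C_v$ be the set of nodes with an increasing path to $v$, including $v$ itself. It lies in the Euclidean ball of radius $R$ around $v$, and the sets of adjacent nodes are nested. Let $c_v$ and $\rho_v$ be the center and the \emph{squared} radius of the smallest Euclidean ball containing $C_v$. Then $0\le\rho_v\le R^2$ and $|c_v-v|\le R$. The next property of enclosing balls is standard (cf.\ \cite{BHI02}).

\begin{observation}\label{obs:centers}
If $u$ and $v$ are adjacent, then $|c_u-c_v|^2\le|\rho_u-\rho_v|$.
\end{observation}
\begin{proof}
Say that $C_u\subseteq C_v$. The center $c_u$ is a convex combination $\sum_y\mu_yy$ of points $y\in C_u$ with $|y-c_u|^2=\rho_u$. Otherwise, moving it slightly towards the convex hull of these points would give a smaller ball. Therefore, $\rho_v\ge\sum_y\mu_y|y-c_v|^2=\rho_u+|c_u-c_v|^2$.
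\end{proof}

Build a binary tree of intervals by starting from $[0,R^2]$ at depth $0$ and repeatedly partitioning each interval into two halves. Stop at a depth at which every interval contains at most one distinct value $\rho_v$, and discard the intervals that contain none. For a remaining interval $I$ and a point $x\in\mathbb R^d$, let
\[
f_I(x)=\min\{|x-v|\mid v\in V,\ \rho_v\in I\}.
\]
Each $f_I$ is $1$-Lipschitz. If $I$ is not a leaf, then $f_I$ is the minimum of the functions of its children. Set $\eta_i=2^{-|i-\ell|/4}/12$, and note that $\sum_{i\ge0}\eta_i\le1$.

Each point $x$ defines a random descent from the root to a leaf. At an interval with one child, it moves to that child. At an interval $I$ of depth $i$ with two children $I_0,I_1$, it moves to $I_0$ with probability
\[
\lambda_I(x)=\min\left\{1,\ \max\left\{0,\ \frac12+\frac{f_{I_1}(x)-f_{I_0}(x)}{2\eta_i}\right\}\right\},
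\]
and to $I_1$ otherwise. The function $\lambda_I$ is $(1/\eta_i)$-Lipschitz. Let $w_I(x)$ be the probability that the descent visits $I$.

\begin{observation}\label{obs:near}
If $x\in D$ and $w_I(x)>0$, then $f_I(x)\le2$.
\end{observation}
\begin{proof}
At the root, the value of $f$ is at most $1$. A step from depth $i$ that has positive probability increases it by at most $\eta_i$.
\end{proof}

For a leaf $I$ and a point $x$ with $f_I(x)<3$, let $c_I(x)=c_v$, where $v$ is any node with $\rho_v\in I$ and $|x-v|<3$. Two such nodes are adjacent and have the same squared radius, so they have the same center by Observation \ref{obs:centers}. Thus, $c_I$ is well defined and locally constant on the open set $\{f_I<3\}$. Put $c_I=0$ elsewhere, and define
\[
F(x)=\sum_{I\text{ leaf}}w_I(x)\,c_I(x)\qquad\text{for }x\in D.
\]
By Observation \ref{obs:near}, $w_I$ vanishes near every point of $D$ at which $f_I\ge3$. Consequently, each $x\in D$ has a neighborhood in $D$ on which
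\begin{equation}\label{eq:frozen}
F(x')=\sum_{I\text{ leaf}}w_I(x')\,c_I(x).
\end{equation}
So $F$ is locally Lipschitz, and hence Lipschitz on the ball $D$. Observation \ref{obs:near} also gives
\begin{equation}\label{eq:move}
|F(x)-x|\le R+2\qquad\text{for all }x\in D.
\end{equation}

\begin{lemma}\label{lem:jacobian}
For almost every $x\in D$, it holds that $|\det F'(x)|\le(5000R/d^{3/2})^d$.
\end{lemma}
\begin{proof}
Fix an interior point $x$ at which all the functions $\lambda_I$ are differentiable. For an interval $J$, let $F_J$ be the expected value of $c_I(x)$, where $I$ is the leaf reached by the descent of $x$ started at $J$. Differentiating \eqref{eq:frozen} yields
\[
F'(x)=\sum_{i\ge0}A_i,\qquad A_i=\sum_Iw_I(x)\,(F_{I_0}-F_{I_1})\,\nabla\lambda_I(x)^{\mathsf T},
\]
where the last sum is over the intervals $I$ of depth $i$ that have two children. In particular, $A_i$ has rank at most $2^i$.

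The term of $I$ vanishes unless $w_I(x)>0$ and $0<\lambda_I(x)<1$, since the gradient is zero at an extremum. If both conditions hold, then every leaf contributing to $F_{I_0}$ or $F_{I_1}$ has positive weight at $x$. By Observation \ref{obs:near}, these two vectors are convex combinations of centers $c_v$ with $|v-x|\le2$ and $\rho_v\in I$. Such nodes are pairwise adjacent, and $I$ has length $R^22^{-i}$. Observation \ref{obs:centers} therefore gives $|F_{I_0}-F_{I_1}|\le R2^{-i/2}$. The weights at depth $i$ sum to $1$, so
\[
\|A_i\|_*\le R2^{-i/2}/\eta_i=12R\cdot2^{-i/2+|i-\ell|/4}.
\]
For $0\le j\le\ell$ and $i\ge j$, we have $|i-\ell|\le(i-j)+(\ell-j)$. Summing a geometric series,
\[
\Bigl\|\sum_{i\ge j}A_i\Bigr\|_*\le\frac{12R\cdot2^{(\ell-j)/4-j/2}}{1-2^{-1/4}}\le76R\,d^{1/4}2^{-3j/4}.
\]

Given $1\le k\le d$, let $j\ge0$ be the largest integer with $2^{j+1}-1\le k$. Then $j\le\ell$ and $2^j>k/4$. The matrix $\sum_{i<j}A_i$ has rank at most $2^j-1\le k-2^j$. By Weyl's inequality,
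\[
\sigma_k(F'(x))\le\sigma_{2^j}\Bigl(\sum_{i\ge j}A_i\Bigr)\le2^{-j}\Bigl\|\sum_{i\ge j}A_i\Bigr\|_*\le76R\,d^{1/4}2^{-7j/4}\le860R\,d^{1/4}k^{-7/4}.
\]
Multiplying over $k$ and using $d!\ge(d/e)^d$, we get $|\det F'(x)|\le(860e^{7/4}R/d^{3/2})^d$. Finally, $860e^{7/4}<5000$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:grid}]
Suppose that $T\le d^{3/2}/120000$, so that $R\le d^{3/2}/20000$. By Lemma \ref{lem:jacobian}, $\vol(F(D))\le4^{-d}\vol(D)$. On the other hand, $R+2\le d^2/2$. Hence, by \eqref{eq:move}, for every $z$ with $|z|\le d^2/2$ the continuous map $x\mapsto z+x-F(x)$ sends $D$ into itself. By Brouwer's theorem it has a fixed point, at which $F(x)=z$. Thus, $\vol(F(D))\ge2^{-d}\vol(D)$, a contradiction.
\end{proof}

\subsection{The Round Lower Bounds}

Theorem \ref{thm:lower-intro} is the case $k=n$ of the following statement. The bound is superlogarithmic in $n$ already for rank $k=2^{\log^{0.7}n}=n^{o(1)}$.

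\begin{theorem}\label{thm:lower}
Let $k$ be sufficiently large and let $n\ge k$. Suppose that a $T$-round algorithm, possibly with shared randomness, solves HMM with probability at least $2^{-k^{1/6}}$ on every hypergraph with node set $[n]$ and rank at most $k$. Then $T=\Omega((\log k/\log\log k)^{3/2})$.
\end{theorem}
\begin{proof}
Let $N=\lfloor k^{1/10}\rfloor$, and let $d$ be the largest power of two with $d^{3d}\le N$. Then $d=\Omega(\log k/\log\log k)$, and the nodes of $G_d$ can be given identifiers in $[N]$. By Lemma \ref{lem:main-intro} and Remark \ref{rem:general}, $\IO$ returns an ordering of $G_d$ of diameter at most $T$ with probability greater than $2^{-k^{1/6}}-2^{-N^2}\ge0$. In particular, such an ordering exists, and Lemma \ref{lem:grid} gives $T>d^{3/2}/120000$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mis}]
Choose $d$ from $N$ as above. Consider the graph whose nodes are the labels in $\bigcup_{v\in V}L(v,\omega_v)$, in which two labels are adjacent if their hyperedges in $H(G_d,\omega)$ intersect. The labels serve as identifiers. This graph is covered by at most $N$ cliques $L(v,\omega_v)$, so its independence number is at most $N$. Run a $T$-round MIS algorithm on it. Let $X_v(\omega)$ be the first selected label in $L(v,\omega_v)$, or $(v,\omega_v,1)$ if there is none. For fixed tapes, $X_v$ depends only on the inputs in $B(v,T+1)$. As in Observation \ref{obs:filled}, adjacent outputs are compatible whenever the algorithm succeeds. By Remark \ref{rem:general}, $G_d$ has an ordering of diameter at most $T+1$, and Lemma \ref{lem:grid} completes the proof.
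\end{proof}

\subparagraph*{A larger exponent needs a different skeleton.}
Lemma \ref{lem:grid} is tight up to its constant. To see this, let $W=100d$, and let $a_i(v)$ be the distance from the coordinate $v_i$ to $W\mathbb Z$. Choose $j(v)\in[d+1]$ so that no $a_i(v)$ lies in $[20j(v)-7,20j(v)+7]$. Assign a box to $v$ as follows. If $a_i(v)<20j(v)$, its $i$-th side is the interval of length $2W$ centered at the multiple of $W$ nearest to $v_i$. Otherwise, it is the interval between consecutive multiples of $W$ that contains $v_i$. If $u,v$ are adjacent and $j(u)\le j(v)$, then the box of $u$ is contained in that of $v$, since their coordinates differ by at most $6$. Ordering the nodes by the volume of their boxes, with ties broken arbitrarily, therefore gives diameter $O(W\sqrt d)=O(d^{3/2})$.

\end{document}
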